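\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tv}[1]{\left\lVert#1\right\rVert_{\mathrm{TV}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Law}{\mathcal{L}_\omega}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}

\title[Cut-off for Exponentially Mixing Flows]{Cut-off for Small Diffusive Perturbations of Exponentially Mixing Flows in Dimension Two}
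\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cut-off Phenomenon, Total Variation Distance, Passive Scalars, Enhanced Dissipation, Lyapunov Exponents.}

\begin{document}

\begin{abstract}
We consider a particle of small diffusivity $\kappa$ carried by an incompressible flow on the two dimensional torus. The velocity field is periodic or stationary in time and $\mathcal{C}^2$ in space. We prove that exponential mixing of the flow implies a total variation cut-off, from most starting points, at time $\lambda^{-1}\log(1/\kappa)$, where $\lambda$ is the Lyapunov exponent. The $L^2$ norm of any fixed passive scalar has a cut-off at half this time. Both windows are bounded by the fluctuations of the finite time Lyapunov exponents. The results apply to the stochastic Navier--Stokes equations, to Pierrehumbert's random shears and to noisy Anosov maps.
\end{abstract}
\maketitle

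\section{Introduction}

A tracer of diffusivity $\kappa$ needs a time of order $1/\kappa$ to spread over a fluid at rest. Chaotic stirring shortens this time dramatically, and much work has gone into quantifying the effect. For a Lipschitz flow which mixes exponentially fast, Y. Feng \& G. Iyer \cite{FI} and M. Coti Zelati, M. Delgadino \& T. Elgindi \cite{CDE} bounded the dissipation time by $C\log^2(1/\kappa)$, while the general lower bound is $c\log(1/\kappa)$. The logarithmic order has been established for particular systems: by A. Fannjiang, S. Nonnenmacher \& L. Wo{\l}owski \cite{FNW} for Anosov maps, by J. Bedrossian, A. Blumenthal \& S. Punshon-Smith \cite{BBP1} for the stochastic Navier--Stokes equations, and by W. Cooperman, G. Iyer \& S. Son \cite{CIS} for a class of random flows. The constants in these upper and lower bounds do not match. A sharp constant was found by A. Fannjiang \& L. Wo{\l}owski \cite{FW} for linear automorphisms of the torus, where Fourier analysis is available.

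We ask whether the passage to equilibrium is abrupt, and at what time it occurs. T.-C. Liang \& M. West \cite{LW} gave numerical evidence of abrupt behavior in chaotic mixing. To the best of our knowledge, it has not been proved for any of the nonlinear flows just mentioned. We prove it for all exponentially mixing $\mathcal{C}^2$ flows on the two dimensional torus.

Abrupt convergence is known as the \emph{cut-off phenomenon}, a name due to D. Aldous \& P. Diaconis \cite{AD}; see J. Salez \cite{SA} for a recent account. Our distances to equilibrium depend on a random velocity field and on the starting point, so we use averaged forms of the usual definitions. Let $d_\kappa:[0,\infty)\to[0,1]$ be random non-increasing functions and let $t_\kappa\to\infty$ as $\kappa\to0$.

\begin{definition}[Cut-Off]
The family $\{d_\kappa\}$ has a cut-off at $t_\kappa$ if $d_\kappa(ct_\kappa)$ converges in probability to $1$ for $0<c<1$ and to $0$ for $c>1$.
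\end{definition}

\begin{definition}[Window Cut-Off]\label{def:window}
The family $\{d_\kappa\}$ has a window cut-off at $(t_\kappa,w_\kappa)$ if $w_\kappa=o(t_\kappa)$ and
\[
\lim_{c\to-\infty}\liminf_{\kappa\to0}\E\, d_\kappa(t_\kappa+cw_\kappa)=1,\qquad
\lim_{c\to+\infty}\limsup_{\kappa\to0}\E\, d_\kappa(t_\kappa+cw_\kappa)=0.
\]
\end{definition}

The second property implies the first.

Our method comes from G. Barrera \& M. Jara \cite{BJ1}, who proved cut-off for small perturbations of a one dimensional flow with an attracting point; see \cite{BJ2} for higher dimensions. They linearize along the trajectory, and they use a change of measure on a short time interval to turn closeness of paths into closeness in total variation. In a chaotic flow the linearization describes the law of the particle only during the first half of the mixing time. We therefore use it to construct the change of measure instead.

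Suppose the particle receives a kick near the middle of its history. The unstable component of the kick can be traced back to the start, and the stable component can be carried forward to the end. If the history is longer than $\lambda^{-1}\log(1/\kappa)$, both components become smaller than the noise, which absorbs them. Hence we may insert kicks much larger than the noise at almost no cost in total variation. Two such kicks, separated by a short period of mixing, make the law uniform.

Other ingredients have classical origins. Integrating by parts along unstable directions while transporting along stable ones is the mechanism of Ruelle's linear response formula \cite{RU2}. Thickening unstable curves in order to apply mixing goes back to Margulis \cite{MA}. The covering argument for the lower bound is that of Ruelle's entropy inequality \cite{RU1}. We control the derivative along noisy trajectories with the avalanche principle of M. Goldstein \& W. Schlag \cite{GS}.

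Section \ref{sec:model} introduces the model and states the main theorem. Section \ref{sec:linear} studies the linearization and proves the lower bounds. Section \ref{sec:general} constructs the changes of measure and completes the proof. Section \ref{sec:pulsed} extends the result to maps. Appendix \ref{app:flow} contains two elementary facts about the flow, and Appendix \ref{app:tools} states the external tools.

\section{Stochastic Perturbations: Mixing Flows}\label{sec:model}

Let $\T=\R^2/\mathbb{Z}^2$, with Lebesgue measure $\Leb$. Let $\vartheta$ be an ergodic measure preserving transformation of a probability space $\Omega$. Let $u=u_\omega(t,x)$, with $\omega\in\Omega$ and $t\ge0$, be a jointly measurable velocity field on $\T$, and let $\Phi_t$ be its flow. When $\Omega$ is a single point, the following definition describes deterministic time periodic fields.

\begin{definition}[Mixing Field]\label{def:mixing}
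We call $u$ a mixing field if:
\begin{itemize}
\item[$i)$] $\operatorname{div}u=0$ and $u_\omega(t+1,x)=u_{\vartheta\omega}(t,x)$.
\item[$ii)$] $\E\int_0^1\|u(t,\cdot)\|_{\mathcal{C}^2}^2\,dt<\infty$.
\item[$iii)$] There are a constant $a>0$ and an almost surely finite random variable $H$ such that, for all $n\in\mathbb{N}$ and $\varphi,\psi\in\mathcal{C}^1(\T)$,
\begin{equation}\label{eq:mix}
\left|\int\varphi\cdot(\psi\circ\Phi_n)-\int\varphi\int\psi\right|\le H(\omega)\,e^{-an}\|\varphi\|_{\mathcal{C}^1}\|\psi\|_{\mathcal{C}^1}.
\end{equation}
\end{itemize}
\end{definition}

For a planar Brownian motion $W$ independent of $\omega$, consider
\begin{equation}\label{eq:sde}
dX_t^x=u(t,X_t^x)\,dt+\sqrt{2\kappa}\,dW_t,\qquad X^x_0=x.
\end{equation}
Its forward equation is the advection--diffusion equation
\begin{equation}\label{eq:pde}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad\theta(0)=\theta_0.
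\end{equation}
We write $\Law$ for a law with the velocity field held fixed, and we put
\[
d_\kappa(t,x):=\tv{\Law(X_t^x)-\Leb},\qquad\text{where }\tv{\mu-\nu}:=\sup_B|\mu(B)-\nu(B)|.
\]
Since $\Leb$ is invariant, $d_\kappa(t,x)$ and $\|\theta(t)\|_{L^2}$ are non-increasing in $t$. Unless we say otherwise, $x$ is uniform on $\T$ and independent of $(\omega,W)$. The symbols $\PP$ and $\E$ refer to all the randomness.

By Lemma \ref{lem:lyap}, $n^{-1}\log\|D\Phi_n(x)\|$ converges almost surely to a constant $\lambda\ge0$, the Lyapunov exponent. Put $\Phi_{i,j}:=\Phi_j\circ\Phi_i^{-1}$ and $K_j:=\int_{j-1}^j\|u(t,\cdot)\|_{\mathcal{C}^2}\,dt$. The fluctuations of the unperturbed flow up to time $n$ are measured by
\[
F_n:=\max_{0\le i\le j\le n}\Big|\log\|D\Phi_{i,j}(\Phi_i(x))\|-\lambda(j-i)\Big|+\max_{1\le j\le n}K_j.
\]

\begin{definition}[Admissible Window]
A deterministic family $w_\kappa$ is admissible if $\log\log(1/\kappa)\le w_\kappa=o(\log(1/\kappa))$ and $F_{\lceil\log(1/\kappa)\rceil}/w_\kappa$ is tight as $\kappa\to0$.
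\end{definition}

Lemma \ref{lem:lyap} also shows that $F_n=o(n)$ almost surely, so admissible windows always exist.

\begin{theorem}[General Case]\label{thm:main}
Let $u$ be a mixing field. Then $\lambda>0$. Put
\[
t_\kappa:=\frac1\lambda\log\frac1\kappa,
\]
and let $w_\kappa$ be any admissible window.
\begin{itemize}
\item[$a)$] The distance $d_\kappa(\cdot,x)$ has a window cut-off at $(t_\kappa,w_\kappa)$.
\item[$b)$] For every $\theta_0\in L^2(\T)$ with mean zero and norm one, the function $t\mapsto\|\theta(t)\|_{L^2}$ has a window cut-off at $(t_\kappa/2,w_\kappa)$.
\end{itemize}
\end{theorem}

The proof is completed at the end of Section \ref{sec:general}.

\begin{remark}[Examples]
Consider the stationary solution of the stochastic Navier--Stokes equations on $\T$, at any fixed viscosity, with a forcing as in \cite{BBP2}. It satisfies $i)$ and $ii)$, and the main theorem of \cite{BBP2} gives \eqref{eq:mix} with $H^1$ norms in place of $\mathcal{C}^1$ norms, which is stronger. The same estimate is proved in \cite{BCG} for Pierrehumbert's alternating sine shears with independent uniform phases. Theorem \ref{thm:main} applies to both models. Whenever the law of $u$ is translation invariant, the law of $d_\kappa(t,x)$ does not depend on $x$, and $a)$ holds for every fixed starting point.
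\end{remark}

\begin{remark}[Scope]
For data of mean zero, $\|\theta(t)\|_{L^1}\le2\|\theta_0\|_\infty\int d_\kappa(t,x)\,dx$. Thus all bounded data, even those depending on $\kappa$ and $\omega$, are homogenized by time $(1+o(1))t_\kappa$. We make no claim about the worst starting point, about the $L^2$ operator norm estimated in \cite{FI,CDE}, or about a cut-off profile.
\end{remark}

\section{The Linearized Dynamics}\label{sec:linear}

Throughout the proofs,
\[
\sigma:=\sqrt\kappa,\qquad\ell:=\log(1/\sigma),\qquad\Gamma:=e^{bw_\kappa},
\]
where $b\ge2$ is a parameter. For fixed $b$ and small $\kappa$ we have $\ell^2\le\Gamma=\sigma^{-o(1)}$. We always let $\kappa\to0$ first and $b\to\infty$ afterwards. A family of events is called \emph{likely} if
\[
\lim_{b\to\infty}\liminf_{\kappa\to0}\PP(\cdot)=1.
\]
Constants $C$ do not depend on $\kappa$ or $b$. For $v,v'\in\R^2$ we write $v\wedge v':=\det(v,v')$. A matrix $A\in SL_2(\R)$ preserves $\wedge$ and satisfies $\|A^{-1}\|=\|A\|\ge1$.

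Let $f_j:=\Phi_{j-1,j}$, and let $g_j$ be the solution map of \eqref{eq:sde} from time $j-1$ to time $j$. Both are $\mathcal{C}^2$ diffeomorphisms with Jacobian one. Put $\xi_j:=\sup_{j-1\le t\le j}|W_t-W_{j-1}|$. By Lemma \ref{lem:gronwall} there is an absolute constant $C_0\ge3$ such that $N_j:=C_0e^{C_0K_j}$ satisfies
\begin{equation}\label{eq:basic}
\begin{gathered}
\|D^kf_j^{\pm1}\|_\infty\le N_j\quad\text{and}\quad\|D^kg_j^{\pm1}\|_\infty\le N_j\qquad(k=1,2),\\
\|g_j^{\pm1}-f_j^{\pm1}\|_{\mathcal{C}^1}\le\sigma\xi_jN_j.
\end{gathered}
\end{equation}
Along an orbit $y_j=g_j(y_{j-1})$ we write
\[
A_j:=Dg_j(y_{j-1}),\qquad A_{i,j}:=A_jA_{j-1}\cdots A_{i+1},\qquad A_{i,i}:=\mathrm{Id}.
\]
We first compare noisy and noiseless orbits over a small fraction of the time scale $\ell$.

\begin{lemma}[Zeroth Order Approximation]\label{lem:zero}
There is $\delta\in(0,1)$ such that, for every $R>0$, the following holds with probability tending to one. Let $0\le i\le j\le k\le R\ell$ with $k-i\le\delta\ell$. Start an orbit of the maps $f$ and an orbit of the maps $g$ from any common point at time $i$. Then their positions at time $k$ differ by at most $\sigma^{1/2}$, and so do their derivative matrices from time $j$ to time $k$.
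\end{lemma}

\begin{proof}
Put $\Pi:=N_{i+1}\cdots N_k$ and $\xi^*:=\max_{p\le R\ell}\xi_p$. By \eqref{eq:basic} and telescoping, the positions differ by at most $(k-i)\sigma\xi^*\Pi$ and the matrices by at most $2(k-i)^2\sigma\xi^*\Pi^2$. Let $M:=\E\log N_1$. The ergodic theorem gives $\log\Pi\le M(k-i)+o(\ell)$ almost surely, uniformly in $i$ and $k$. Also $\xi^*\le\ell$ with probability tending to one. For $\delta:=1/(5M)$, both errors are therefore at most $\sigma^{3/5-o(1)}$.
\end{proof}

The next proposition shows that the noise does not change the Lyapunov exponent on the whole time scale $\ell$.

\begin{proposition}[Growth Along the Noisy Trajectory]\label{prop:growth}
Fix $R>0$. Let $y_0$ be uniform and independent of $(\omega,W)$. Let $\G$ be the event that $N_j\le\Gamma$ and $\xi_jN_j\le\Gamma/2$ for $1\le j\le R\ell$, and that
\begin{equation}\label{eq:growth}
\Gamma^{-1}\le e^{-\lambda(j-i)}\|A_{i,j}\|\le\Gamma\qquad\text{for }0\le i\le j\le R\ell.
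\end{equation}
Then $\G$ is likely.
\end{proposition}

\begin{proof}
By stationarity and admissibility, $w_\kappa^{-1}\max_{j\le R\ell}K_j$ is tight. Since $\xi^*\le\ell\le e^{w_\kappa}$ with probability tending to one, the first two conditions are likely. It remains to show that $w_\kappa^{-1}\max_{i\le j\le R\ell}|e_{i,j}|$ is tight, where
\[
e_{i,j}:=\log\|A_{i,j}\|-\lambda(j-i).
\]

Let $m:=\lfloor\delta\ell/5\rfloor$. Every interval $[i,j]$ of length at most $4m$ lies in one of boundedly many intervals $[km,(k+5)m]$. The maps $g_j$ preserve area, so $y_{km}$ is uniform and independent of $\omega$. Hence the derivatives along the noiseless orbit started from $y_{km}$ at time $km$ have the same joint law as those in the definition of $F_{5m}$. All the matrices involved have norm at least one, so Lemma \ref{lem:zero} allows us to compare the logarithms of their norms. We find that
\[
e^*:=\max\{|e_{i,j}|:\ 0\le i\le j\le R\ell,\ j-i\le4m\}
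\]
is tight after division by $w_\kappa$.

Now let $j-i>4m$. Cut $[i,j]$ into a bounded number of consecutive intervals with lengths in $[m,2m]$, and let $M_1,\dots,M_q$ be the corresponding matrices. If $\lambda=0$, submultiplicativity gives $0\le e_{i,j}\le qe^*$.

Suppose $\lambda>0$. Since $w_\kappa=o(m)$, with probability tending to one we have $\|M_p\|\ge\mu:=e^{\lambda m/2}$ and
\[
\log\|M_{p+1}\|+\log\|M_p\|-\log\|M_{p+1}M_p\|\le3e^*<\tfrac12\log\mu,
\]
simultaneously for all $i,j,p$. Theorem \ref{thm:avalanche} then gives $|e_{i,j}|\le2qe^*+Cq/\mu$.
\end{proof}

The following deterministic lemma confines nearby trajectories to a thin rectangle.

\begin{lemma}[First Order Approximation]\label{lem:first}
Let $g_1,\dots,g_n$ be diffeomorphisms of $\T$ with Jacobian one and $\|D^2g_j\|_\infty\le\Gamma$, where $\Gamma\ge n+1$. Let $y_0,\dots,y_n$ be an orbit satisfying \eqref{eq:growth} for $0\le i\le j\le n$. Let $y'_0,\dots,y'_n$ satisfy $\dist(y_0',y_0)\le\Gamma\sigma$ and $\dist(y_j',g_j(y_{j-1}'))\le\Gamma\sigma$.
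\begin{itemize}
\item[$i)$] If $4\Gamma^6\sigma e^{\lambda n}\le1$, then $\dist(y_n',y_n)\le2\Gamma^3\sigma e^{\lambda n}$.
\item[$ii)$] If $4\Gamma^6\sigma e^{2\lambda n}\le1$, then $y_n'$ lies in a rectangle with sides $4\Gamma^3\sigma e^{\lambda n}$ and $4\Gamma^4\sigma$ which depends only on the maps and on $y_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Lift to $\R^2$ and put $z_j:=y_j'-y_j$. Taylor's formula gives
\[
z_j=\sum_{i=0}^jA_{i,j}r_i,\qquad r_0=z_0,\qquad|r_i|\le\Gamma\sigma+\Gamma|z_{i-1}|^2\quad(i\ge1).
\]
If $|z_i|\le2\Gamma^3\sigma e^{\lambda i}$ for all $i<j$, then
\[
|z_j|\le\Gamma^3\sigma e^{\lambda j}+4\Gamma^9\sigma^2e^{2\lambda j}\le2\Gamma^3\sigma e^{\lambda j}.
\]
This proves $i)$ by induction.

Under the hypothesis of $ii)$, the same estimates give $|r_i|\le2\Gamma\sigma$. Choose a unit vector $e$ with $|A_{0,n}e|=\|A_{0,n}\|$ and put $U_i:=A_{0,i}e$. The component of $A_{i,n}r_i$ orthogonal to $U_n$ has length
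\[
\frac{|U_n\wedge A_{i,n}r_i|}{|U_n|}=\frac{|U_i\wedge r_i|}{|U_n|}\le\Gamma^2|r_i|.
\]
Summing over $i$, the component of $z_n$ orthogonal to $U_n$ is at most $2\Gamma^4\sigma$.
\end{proof}

For deterministic systems, the next fact is known in much greater generality \cite{DKR}.

\begin{corollary}\label{cor:positive}
The Lyapunov exponent of a mixing field is positive.
\end{corollary}

\begin{proof}
Suppose $\lambda=0$ and take $n:=\lceil4\ell/a\rceil$. On $\G$, Lemma \ref{lem:first} applies to the noiseless orbits starting in the ball $B$ of center $y_0$ and radius $\sigma$. Thus $\Phi_n(B)$ lies in a ball of radius $2\Gamma^3\sigma=o(1)$. Choose a probability density $\varphi$ supported in $B$ with $\|\varphi\|_{\mathcal{C}^1}\le C\sigma^{-3}$. Choose $\psi$ equal to one on $\Phi_n(B)$, with $\int\psi\le1/2$ and $\|\psi\|_{\mathcal{C}^1}\le C$. Then \eqref{eq:mix} gives $1/2\le CH\sigma$ on a likely event, which is impossible.
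\end{proof}

From now on we take $R:=5/\lambda$. For fixed $b$ and small $\kappa$, all the times used below are at most $R\ell$.

\begin{proposition}[Before the Cut-Off]\label{prop:lower}
The first limit in Definition \ref{def:window} holds in both parts of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
For part $a)$, put
\[
n:=\left\lfloor\frac{2\ell-41\log\Gamma}{5\lambda}\right\rfloor,\qquad T:=5n.
\]
Then $e^{2\lambda n}\le\sigma^{-4/5}$, so Lemma \ref{lem:first} $ii)$ applies on intervals of length $n$. Divide $\T$ into equal squares with side in $[\sigma/2,\sigma]$. Fix $(\omega,x)$, and call a Brownian path \emph{good} if $\G$ occurs with $y_0=x$. Let $\mathcal{S}_k$ be the set of squares that contain $X^x_{kn}$ for some good path. Then $|\mathcal{S}_0|\le1$.

For each square in $\mathcal{S}_k$, select one good path whose trajectory is in that square at time $kn$. By \eqref{eq:basic}, the maps $g_j$ of any two good paths differ by at most $\Gamma\sigma$. Hence all good trajectories in this square at time $kn$ lie, at time $(k+1)n$, in a single rectangle of Lemma \ref{lem:first}. This rectangle meets at most $\Gamma^8e^{\lambda n}$ squares.

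It follows that $|\mathcal{S}_5|\le\Gamma^{40}e^{\lambda T}$. The union of the squares in $\mathcal{S}_5$ has area at most $\Gamma^{40}\sigma^2e^{\lambda T}\le\Gamma^{-1}$. Therefore
\[
d_\kappa(T,x)\ge\PP(\G\mid\omega,x)-\Gamma^{-1}.
\]
Since $T\ge t_\kappa-Cbw_\kappa$, the claim follows from Proposition \ref{prop:growth} and monotonicity in time.

For part $b)$, we may assume that $\theta_0$ is continuous, because \eqref{eq:pde} contracts $L^2$. Put $T:=\lfloor(\ell-7\log\Gamma)/\lambda\rfloor$. On $\G$, apply Lemma \ref{lem:first} $i)$ to the maps $g_T^{-1},\dots,g_1^{-1}$, comparing the reversed noisy trajectory with the noiseless backward orbit of $X_T^x$. This gives $\dist(\Phi_T^{-1}(X_T^x),x)\le2\Gamma^{-4}$. Since $\theta_0\circ\Phi_T^{-1}$ has norm one,
\begin{align*}
\E\|\theta(T)\|_{L^2}&\ge\E\int\theta(T)\cdot(\theta_0\circ\Phi_T^{-1})
=\E\big[\theta_0(x)\,\theta_0(\Phi_T^{-1}(X_T^x))\big]\\
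&\ge1-o(1)-2\|\theta_0\|_\infty^2\,\PP(\G^c).
\end{align*}
As $T\ge t_\kappa/2-Cbw_\kappa$, we conclude as before.
\end{proof}

\section{The Nonlinear Case}\label{sec:general}

We start by showing that a displacement smaller than the noise is harmless at either end of the time interval. This is a version of the short time change of measure of \cite{BJ1}. Put
\[
J_j:=\Big(\int_{j-1}^j(1+\|\nabla u(t,\cdot)\|_\infty)^2\,dt\Big)^{1/2}.
\]

\begin{proposition}[Absorbing a Small Kick]\label{prop:girsanov}
For every integer $T\ge1$, every $x\in\T$ and every $v\in\R^2$,
\[
\tv{\Law(X_T^{x+v})-\Law(X_T^x)}\le\frac{J_1|v|}{\sigma},\qquad
\tv{\Law(X_T^x+v)-\Law(X_T^x)}\le\frac{J_T|v|}{\sigma}.
\]
\end{proposition}

\begin{proof}
Let $h(t):=(1-t)_+$ for the first inequality and $h(t):=(t-T+1)_+$ for the second. The process $X^x_t+h(t)v$ solves \eqref{eq:sde} with the additional adapted drift
\[
h'(t)v+u(t,X_t^x)-u(t,X_t^x+h(t)v).
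\]
On $[0,T]$, this drift vanishes outside one unit interval $[j-1,j]$ and is bounded by $|v|(1+\|\nabla u(t,\cdot)\|_\infty)$. By Girsanov's theorem, the relative entropy of the law of this process, with respect to the solution of \eqref{eq:sde} from the same initial point, is at most $J_j^2|v|^2/(4\sigma^2)$. Pinsker's inequality finishes the proof.
\end{proof}

The next proposition is the main step. It concerns a fixed sequence of maps $g_1,\dots,g_T$ and a fixed number $\lambda>0$. Fix also unit vectors $e,e'$. Along an orbit define
\[
U_j:=A_{0,j}e,\qquad S_j:=A_{j,T}^{-1}e',\qquad\Lambda:=U_j\wedge S_j.
\]
The number $\Lambda$ does not depend on $j$. We call the starting point of the orbit \emph{$\Gamma$-regular} if all the quantities
\begin{equation}\label{eq:regular}
e^{-\lambda j}|U_j|,\qquad e^{-\lambda(T-j)}|S_j|\qquad(0\le j\le T),\qquad e^{-\lambda T}|\Lambda|
\end{equation}
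belong to $[\Gamma^{-1},\Gamma]$. Below, $\zeta$ and $\zeta'$ are independent standard Gaussian vectors in $\R^2$, and $k_r$ is the density of $r\zeta$ on $\T$.

\begin{proposition}[Absorbing Large Kicks]\label{prop:shadow}
There is an absolute constant $C_1$ with the following property. Let $g_1,\dots,g_T$ be $\mathcal{C}^2$ diffeomorphisms of $\T$ with Jacobian one and $\|D^2g_j\|_\infty\le\Gamma$, where $\Gamma\ge\max\{3,T,e^\lambda\}$. Fix $x\in\T$, $\sigma_0,\sigma_1>0$ and $v_1,\dots,v_T\in\R^2$. For $s\in[0,1]$ let
\[
Z_0:=x+\sigma_0\zeta,\qquad Z_j:=g_j(Z_{j-1})+sv_j,
\]
and let $\nu_s$ be the law of $Z_T+\sigma_1\zeta'$. Let $p$ be the probability that $Z_0$ is not $\Gamma$-regular for the maps $g_j$. Then
\[
\tv{\nu_1-\nu_0}\le2p+\Gamma^{C_1}\sum_{i=1}^T|v_i|\Big(1+\frac{e^{-\lambda i}}{\sigma_0}+\frac{e^{-\lambda(T-i)}}{\sigma_1}\Big).
\]
\end{proposition}

\begin{proof}
We regard $Z_j$, the matrices $A_j=Dg_j(Z_{j-1})$, and $U_j,S_j,\Lambda$ as functions of $(z,s)\in\R^2\times[0,1]$, where $z$ is a lift of $Z_0$. They are $\mathcal{C}^1$ and periodic in $z$. We write $\lesssim$ for an inequality up to a factor $\Gamma^C$, with $C$ absolute. In particular, sums of $T$ terms and factors $e^\lambda$ are absorbed in this notation.

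\emph{Step 1: localization.} Fix a smooth function $h:\R\to[0,1]$ which equals one on $[-1,1]$ and is supported in $(-2,2)$. Let
\[
\chi(z,s):=\prod_qh\Big(\frac{\log q}{\log\Gamma}\Big),
\]
where $q$ runs over the quantities in \eqref{eq:regular}. The function $\chi$ is $\mathcal{C}^1$, and $\E\chi(Z_0,0)\ge1-p$. All the estimates below are made on the support of $\chi$, where each $q$ lies in $[\Gamma^{-2},\Gamma^2]$.

Every $v\in\R^2$ can be written as
\begin{equation}\label{eq:split}
v=\frac{v\wedge S_i}{\Lambda}\,U_i+\frac{U_i\wedge v}{\Lambda}\,S_i.
\end{equation}
The two coefficients are $\lesssim|v|e^{-\lambda i}$ and $\lesssim|v|e^{-\lambda(T-i)}$, respectively. Since $A_{i,j}U_i=U_j$ and $A_{i,j}S_i=S_j$, we obtain
\begin{equation}\label{eq:Aij}
\|A_{i,j}^{\pm1}\|\lesssim e^{\lambda(j-i)}\qquad(i\le j).
\end{equation}
For any first order derivative $\partial$ in the variables $(z,s)$, the product rule gives
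\begin{equation}\label{eq:product}
\partial U_i=\sum_{j\le i}A_{j,i}(\partial A_j)U_{j-1},\qquad
\partial S_i=-\sum_{j>i}A_{i,j}^{-1}(\partial A_j)S_{j-1},
\end{equation}
and $\|\partial A_j\|\le\Gamma|\partial Z_{j-1}|$.

\emph{Step 2: the compensating direction.} Use \eqref{eq:split} to write $v_i=\alpha_iU_i+\beta_iS_i$. Put $\alpha:=\sum_i\alpha_i$, $\beta:=\sum_i\beta_i$ and $V:=\sum_i|v_i|$. Let $\partial_e$ be the derivative in $z$ along $e$, and let
\[
\D:=\partial_s-\alpha\,\partial_e.
\]
We have $\partial_eZ_j=U_j$ and $\partial_sZ_j=\sum_{i\le j}A_{i,j}v_i$. Hence
\[
\D Z_j=\sum_{i\le j}\beta_iS_j-\sum_{i>j}\alpha_iU_j.
\]
In particular,
\begin{equation}\label{eq:DZ}
\D Z_T=\beta e',\qquad|\D Z_j|\lesssim\sum_i|v_i|e^{-\lambda|i-j|}\le V.
\end{equation}
By \eqref{eq:Aij} and \eqref{eq:product}, $|\D U_j|\lesssim Ve^{\lambda j}$ and $|\D S_j|\lesssim Ve^{\lambda(T-j)}$. Since $\Lambda=U_T\wedge e'$, also $|\D\Lambda|\lesssim Ve^{\lambda T}$. Thus $|\D q|\lesssim V$ for each $q$ in \eqref{eq:regular}, and
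\begin{equation}\label{eq:Dchi}
|\D\chi|\lesssim V.
\end{equation}

\emph{Step 3: the divergence.} We claim that
\begin{equation}\label{eq:div}
|\partial_e\alpha|\lesssim V.
\end{equation}
We have $\|\partial_eA_j\|\lesssim e^{\lambda j}$, so \eqref{eq:product} gives
\[
|\partial_eU_i|\lesssim\sum_{j\le i}e^{\lambda(i-j)}e^{2\lambda j}\lesssim e^{2\lambda i}.
\]
The vector $\partial_eS_i$ may be much larger than $S_i$, but only its component transverse to $S_i$ will matter. Because $A_{i,j}$ preserves $\wedge$,
\[
|S_i\wedge\partial_eS_i|=\Big|\sum_{j>i}S_j\wedge(\partial_eA_j)S_{j-1}\Big|
\lesssim\sum_{j>i}e^{2\lambda(T-j)}e^{\lambda j}\lesssim e^{2\lambda T-\lambda i}.
\]
Differentiate $\alpha_i=(v_i\wedge S_i)/(U_i\wedge S_i)$ and use the planar identity
\[
(v\wedge S')(U\wedge S)-(v\wedge S)(U\wedge S')=-(v\wedge U)(S\wedge S').
\]
The result is
\[
\partial_e\alpha_i=-\frac{(v_i\wedge U_i)(S_i\wedge\partial_eS_i)+(v_i\wedge S_i)(\partial_eU_i\wedge S_i)}{\Lambda^2}.
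\]
Both terms in the numerator are $\lesssim|v_i|e^{2\lambda T}$. This proves \eqref{eq:div}.

\emph{Step 4: integration by parts.} Let $\varphi:\T\to[0,1]$ be measurable and put $\psi:=\varphi*k_{\sigma_1}$, so that $|\nabla\psi|\le1/\sigma_1$. Define
\[
I_\varphi(s):=\E[\chi(Z_0,s)\psi(Z_T)].
\]
Write $\partial_s=\D+\alpha\partial_e$ and integrate the second term by parts against the Gaussian density of $z$. This is legitimate because $\alpha$ is $\mathcal{C}^1$ on a neighborhood of the support of $\chi$. By \eqref{eq:DZ},
\[
I_\varphi'(s)=\E\Big[\psi(Z_T)\,\D\chi+\chi\,\beta\,e'\cdot\nabla\psi(Z_T)+\chi\,\psi(Z_T)\Big(\alpha\,\frac{\zeta\cdot e}{\sigma_0}-\partial_e\alpha\Big)\Big].
\]
Now \eqref{eq:Dchi}, \eqref{eq:div} and the bounds on $\alpha_i$ and $\beta_i$ yield
\[
|I_\varphi(1)-I_\varphi(0)|\le\rho:=\Gamma^C\sum_i|v_i|\Big(1+\frac{e^{-\lambda i}}{\sigma_0}+\frac{e^{-\lambda(T-i)}}{\sigma_1}\Big).
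\]
Taking $\varphi=1$ shows that $\E\chi(Z_0,1)\ge1-p-\rho$. For general $\varphi$ we have $|\nu_s(\varphi)-I_\varphi(s)|\le1-\E\chi(Z_0,s)$. Therefore $|\nu_1(\varphi)-\nu_0(\varphi)|\le2p+2\rho$.
\end{proof}

We now return to the diffusion, smoothed at scale $\sigma_0$ at the start and at scale $\sigma_1$ at the end. The vectors $\zeta$ and $\zeta'$ are independent of $(\omega,W,x)$.

\begin{proposition}[Mixing Between Two Scales]\label{prop:scales}
Let $\sigma_0,\sigma_1\in[\sigma^2,1/2]$ be deterministic, possibly depending on $\kappa$ and $b$. There is a deterministic integer
\[
1\le T\le\frac1\lambda\log\frac1{\sigma_0\sigma_1}+C\log\Gamma
\]
such that the laws $Q_x:=\Law\big(X_T^{x+\sigma_0\zeta}+\sigma_1\zeta'\big)$, taken with $x$ fixed, satisfy
\[
\lim_{b\to\infty}\limsup_{\kappa\to0}\E\int_{\T}\tv{Q_x-\Leb}dx=0.
\]
\end{proposition}

\begin{proof}
Put $r:=\Gamma^{-3C_1-1}$ and $n:=\lceil a^{-1}\log(\Gamma r^{-6})\rceil$, and define
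\[
t_1:=\Big\lceil\frac1\lambda\log\frac1{\sigma_0}\Big\rceil,\qquad t_2:=t_1+n,\qquad
T:=t_2+\Big\lceil\frac1\lambda\log\frac1{\sigma_1}\Big\rceil.
\]
Let $v_{t_1}$ and $v_{t_2}$ be independent copies of $r\zeta$, and let all the other $v_i$ vanish. Let $\widetilde Q_x$ be defined like $Q_x$, but with these two kicks inserted. We compare $\widetilde Q_x$ first with $Q_x$ and then with $\Leb$.

Choose $e$ and $e'$ uniformly on the unit circle, independently of each other and of everything else. For any invertible matrix $A$ and any nonzero vector $v$,
\[
\PP(|Ae|<\Gamma^{-1}\|A\|)\le C\Gamma^{-1},\qquad\PP(|v\wedge e'|<\Gamma^{-1}|v|)\le C\Gamma^{-1}.
\]
The point $x+\sigma_0\zeta$ is uniform and independent of $(\omega,W)$. Proposition \ref{prop:growth} and a union bound, whose cost is $CT/\Gamma=o(1)$, show that this point is likely to be $\Gamma^3$-regular.

Condition on $\omega,W,x,e,e'$ and the kicks. On the likely event $\max_{j\le T}N_j\le\Gamma$, apply Proposition \ref{prop:shadow} with $\Gamma^3$ in place of $\Gamma$. For $i\in\{t_1,t_2\}$ we have $e^{-\lambda i}\le\sigma_0$ and $e^{-\lambda(T-i)}\le\sigma_1$. The second term in that proposition therefore has expectation at most $C\Gamma^{3C_1}r=C/\Gamma$. By convexity of the total variation distance,
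\[
\lim_{b\to\infty}\limsup_{\kappa\to0}\E\int\tv{Q_x-\widetilde Q_x}dx=0.
\]

Next, condition on $\omega$, on $W$ and on the position $z$ just before the first kick. The position just after the second kick has density
\[
y\longmapsto\int k_r(z'-z)\,k_r\big(y-g_{t_2}\circ\cdots\circ g_{t_1+1}(z')\big)\,dz'.
\]
Since $n=o(\ell)$, Lemma \ref{lem:zero} applies. With probability tending to one, replacing $g_{t_2}\circ\cdots\circ g_{t_1+1}$ by $\Phi_{t_1,t_2}$ changes this density by at most $C\sigma^{1/2}/r=o(1)$ in $L^1$, for every $z$. After the replacement, \eqref{eq:mix} and the bound $\|k_r\|_{\mathcal{C}^1}\le Cr^{-3}$ show that the density differs from one by at most
\[
CH(\vartheta^{t_1}\omega)\,e^{-an}r^{-6}\le CH(\vartheta^{t_1}\omega)/\Gamma,
\]
uniformly in $y$ and $z$. This tends to zero in probability, by stationarity. The remaining maps and the final convolution preserve $\Leb$. Hence $\E\int\|\widetilde Q_x-\Leb\|_{\mathrm{TV}}\,dx\to0$ for each $b$.
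\end{proof}

It remains to choose the two scales.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:positive} and Proposition \ref{prop:lower}, only the second limit in Definition \ref{def:window} is left to prove.

For $a)$, take $\sigma_0=\sigma_1=\sigma/\Gamma$ in Proposition \ref{prop:scales}. Then $T\le t_\kappa+Cbw_\kappa$. Proposition \ref{prop:girsanov} gives
\[
d_\kappa(T,x)\le\tv{Q_x-\Leb}+\frac{2(J_1+J_T)}{\Gamma}.
\]
The last term tends to zero in probability, because the $J_j$ are identically distributed. Since $d_\kappa$ is bounded by one and non-increasing in time, letting $\kappa\to0$ and then $b\to\infty$ proves the claim.

For $b)$, assume again that $\theta_0$ is continuous. Take $\sigma_0=1/\Gamma$ and $\sigma_1=\sigma/\Gamma$, so that $T\le t_\kappa/2+Cbw_\kappa$. The signed measure $\int\theta_0(x)Q_x\,dx$ is obtained by solving \eqref{eq:pde} from $\theta_0*k_{\sigma_0}$ up to time $T$ and then convolving with $k_{\sigma_1}$. We use the $L^1$ contraction of \eqref{eq:pde}, the second inequality of Proposition \ref{prop:girsanov} and $\int\theta_0=0$ to get
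\[
\|\theta(T)\|_{L^1}\le\|\theta_0-\theta_0*k_{\sigma_0}\|_{L^1}
+\|\theta_0\|_\infty\Big(\frac{4J_T}{\Gamma}+2\int\tv{Q_x-\Leb}dx\Big).
\]
The first term tends to zero because $\sigma_0\to0$, and the others are handled as in $a)$. Finally, $\|\theta(T)\|_{L^2}^2\le\|\theta_0\|_\infty\|\theta(T)\|_{L^1}$, and $\|\theta(t)\|_{L^2}$ is bounded by one and non-increasing. This proves $b)$.
\end{proof}

\section{Pulsed Diffusions}\label{sec:pulsed}

The same proof covers systems in which stirring and diffusion alternate, as in \cite{FW,FNW}. Let $f_j=f_{\vartheta^{j-1}\omega}$ be $\mathcal{C}^2$ diffeomorphisms of $\T$ with Jacobian one, not necessarily isotopic to the identity. Put $\Phi_n:=f_n\circ\cdots\circ f_1$ and
\[
K_j:=\log\Big(3+\max_{k=1,2}\max_\pm\|D^kf_j^{\pm1}\|_\infty\Big).
\]
For independent standard Gaussian vectors $\zeta_j$, replace \eqref{eq:sde} and \eqref{eq:pde} by
\[
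X_j=f_j(X_{j-1})+\sqrt{2\kappa}\,\zeta_j,\qquad\theta(j)=e^{\kappa\Delta}\big(\theta(j-1)\circ f_j^{-1}\big).
\]
Real times are rounded down to integers.

\begin{theorem}[Pulsed Case]\label{thm:pulsed}
If $\E K_1<\infty$ and \eqref{eq:mix} holds, then all the conclusions of Theorem \ref{thm:main} hold for the pulsed diffusion.
\end{theorem}

\begin{proof}
Apart from stationarity, area preservation and \eqref{eq:mix}, the velocity field entered the proof only through the integrability of $K_1$, the bounds \eqref{eq:basic} and Proposition \ref{prop:girsanov}. The maps $g_j:=f_j+\sqrt{2\kappa}\,\zeta_j$ satisfy \eqref{eq:basic} with $\xi_j:=|\zeta_j|$. Proposition \ref{prop:girsanov} holds with $J_j:=N_j$, by comparing two Gaussian laws with different means at the first or the last step.
\end{proof}

\begin{corollary}[Anosov Maps]
Let $f$ be a $\mathcal{C}^2$ Anosov diffeomorphism of $\T$ with Jacobian one. Then both cut-offs hold with the window $w_\kappa=\sqrt{\log(1/\kappa)}$.
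\end{corollary}

\begin{proof}
Such a map mixes exponentially fast on H\"older functions, which gives \eqref{eq:mix}; see \cite{BO}. Up to an error bounded uniformly in $k$ and $y$, the quantity $\log\|Df^k(y)\|$ is a Birkhoff sum of the H\"older function $\log\|Df|_{E^u}\|$, whose mean is $\lambda$. The centered sums either satisfy the invariance principle \cite{DP} or are bounded. In both cases $F_n/\sqrt n$ is tight.
\end{proof}

\appendix
\section{Elementary Properties of the Flow}\label{app:flow}

\begin{lemma}\label{lem:lyap}
For a mixing field there is a constant $\lambda\ge0$ such that, for almost every $(\omega,x)$, we have $n^{-1}\log\|D\Phi_n(x)\|\to\lambda$ and $F_n=o(n)$.
\end{lemma}

\begin{proof}
We first check that the map $(\omega,x)\mapsto(\vartheta\omega,\Phi_1(x))$ is ergodic. Let $h$ be bounded and invariant. Its integral in $x$ is $\vartheta$-invariant, so after subtracting a constant we may assume that this integral vanishes. For every $n$,
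\[
\E\,h(\omega,x)^2=\E\big[h(\omega,x)\,h(\vartheta^n\omega,\Phi_n(x))\big].
\]
Replacing $h$ by its convolution in $x$ with $k_r$ changes the right side by an amount which tends to zero with $r$, uniformly in $n$. For the convolved function the right side tends to zero as $n\to\infty$, by \eqref{eq:mix} and bounded convergence. Thus $h=0$.

Theorem \ref{thm:oseledets} now provides $\lambda$. Integrability of $K_1$ gives $\max_{j\le n}K_j=o(n)$. Write $B_{i,j}:=D\Phi_{i,j}(\Phi_i(x))$. If $\lambda=0$, then $1\le\|B_{i,j}\|\le\|B_{0,j}\|\|B_{0,i}\|=e^{o(n)}$ uniformly for $i\le j\le n$.

If $\lambda>0$, there are independent vectors $U,S$ such that $|B_{0,j}U|=e^{\lambda j+o(n)}$ and $|B_{0,j}S|=e^{-\lambda j+o(n)}$ uniformly for $j\le n$. The product $B_{0,j}U\wedge B_{0,j}S$ is a nonzero constant. Decomposing a vector in the basis $B_{0,i}U$, $B_{0,i}S$, as in \eqref{eq:split}, gives $\|B_{i,j}\|\le e^{\lambda(j-i)+o(n)}$. The reverse inequality follows from $\|B_{i,j}\|\ge|B_{0,j}U|/|B_{0,i}U|$.
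\end{proof}

\begin{lemma}\label{lem:gronwall}
The maps $f_j$ and $g_j$ of Section \ref{sec:linear} are $\mathcal{C}^2$ diffeomorphisms with Jacobian one, and they satisfy \eqref{eq:basic}.
\end{lemma}

\begin{proof}
Fix the Brownian path. The process $X_t-\sqrt{2\kappa}\,W_t$ solves an ordinary differential equation with the divergence free field $u(t,\cdot+\sqrt{2\kappa}\,W_t)$. This gives the first assertion. Gronwall's inequality, applied to the first and second variational equations, bounds the first two derivatives by $Ce^{CK_j}$. Applied to the difference of a noisy and a noiseless solution, it gives the bound $C\sigma\xi_je^{CK_j}$. Inserting this bound in the difference of the first variational equations gives a bound of the same form for $Dg_j-Df_j$. The inverse maps solve the time reversed equations, whose noise increments are at most $2\xi_j$, so the same argument applies to them.
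\end{proof}

\section{Tools}\label{app:tools}

\begin{theorem}[Oseledets \cite{OS}]\label{thm:oseledets}
Let $B_1,B_2,\dots$ be a stationary ergodic sequence in $SL_2(\R)$ with $\E\log\|B_1\|<\infty$. There is a constant $\lambda\ge0$ such that $n^{-1}\log\|B_n\cdots B_1\|\to\lambda$ almost surely. If $\lambda>0$, there is almost surely a line such that $n^{-1}\log|B_n\cdots B_1v|$ tends to $-\lambda$ for nonzero $v$ on the line and to $\lambda$ for $v$ off the line.
\end{theorem}

\begin{theorem}[Avalanche Principle {\cite[Proposition 2.2]{GS}}]\label{thm:avalanche}
Let $M_1,\dots,M_q\in SL_2(\R)$. Suppose that $\min_p\|M_p\|\ge\mu>q$ and that
\[
\max_{p<q}\big(\log\|M_{p+1}\|+\log\|M_p\|-\log\|M_{p+1}M_p\|\big)<\tfrac12\log\mu.
\]
Then, for an absolute constant $C$,
\[
\Big|\log\|M_q\cdots M_1\|+\sum_{p=2}^{q-1}\log\|M_p\|-\sum_{p=1}^{q-1}\log\|M_{p+1}M_p\|\Big|\le\frac{Cq}{\mu}.
\]
\end{theorem}

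\end{document}
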